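\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SP}{SP}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
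\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{Motivic universality of Chow varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C_{p,d}(\PP^n)$ be the Chow variety of effective $p$-cycles of degree $d$ in complex projective space, where $1\le p\le n-2$.
We prove that the integral motive of every smooth connected projective variety defined over $\Qbar$ is, up to a Tate twist, a direct summand of the motive of $C_{p,d}(\PP^n)$ for all sufficiently large $d$.
The same holds for Chow groups, Lawson homology and integral Hodge structures.
In particular, Chow varieties of space curves have Griffiths groups of infinite rank, and the Hodge conjecture for them is equivalent to the Hodge conjecture for all varieties over $\Qbar$.
We also prove an integral suspension theorem for motives, which identifies the limit over $d$ with the infinite symmetric product of $\PP^{n-p}$.
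\end{abstract}

\maketitle

\section{Introduction and main results}

For integers $0\le p\le n$ and $d\ge0$, let $C_{p,d}(\PP^n)$ be the Chow variety of effective $p$-cycles of degree $d$ in complex projective $n$-space.
It is the symmetric product $\SP^d(\PP^n)$ for $p=0$, a projective space for $p=n-1$, and a point for $p=n$.
For a variety $W$, we write $\CH_q(W)$ for its Chow groups, $L_qH_k(W)$ for its Lawson homology, and $M(W)$ for its Voevodsky motive.
Coefficients are integral unless indicated.

Hu conjectured that the Chow groups of Chow varieties agree with their even homology groups \cite[Conj.~4.9]{Hu}.
For $p=0$, Chen and Hu proved that this is nearly true: the cycle class map is split injective with a finite, sometimes nonzero, cokernel \cite{ChenHuSym}.
For curves of degree at least $13$ in $\PP^3$, they found odd homology and uncountably many algebraically trivial classes \cite{ChenHuCurves}.
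Those classes come from a holomorphic form on a resolution of one component.
This leaves the question of which motives occur in Chow varieties.

Our first main result is that all smooth projective varieties over $\Qbar$ occur.

\begin{theorem}\label{theorem:main}
Let $1\le p\le n-2$, and let $Y$ be a smooth connected complex projective variety defined over $\Qbar$.
For every sufficiently large $d$ there is an integer $r\ge0$ such that $M(Y)(r)[2r]$ is a direct summand of $M(C)$, where $C=C_{p,d}(\PP^n)$.
Moreover, there are split injections
\[
\CH_q(Y)\longrightarrow\CH_{q+r}(C),\qquad
L_qH_k(Y)\longrightarrow L_{q+r}H_{k+2r}(C),
\]
and split injections of mixed Hodge structures
\[
H_k(Y,\ZZ)(r)\longrightarrow H_{k+2r}(C,\ZZ).
\]
These maps and their retractions commute with the cycle class maps.
\end{theorem}

The pair $(p,n)$ is independent of $Y$, so space curves suffice.
The range of $p$ is sharp, by the results recalled above.
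Some restriction on the field of definition is necessary, since there are only countably many Chow varieties.

\begin{corollary}\label{corollary:main}
Fix $1\le p\le n-2$.
\begin{enumerate}
\item For all large $d$, some Griffiths group of $C_{p,d}(\PP^n)$ has infinite rank, and some group $\CH_q(C_{p,d}(\PP^n))/7$ is infinite.
\item Every finite abelian group is a direct summand of $H_*(C_{p,d}(\PP^n),\ZZ)$ for all large $d$.
\item The rational Hodge conjecture, in its homological form, holds for all the varieties $C_{p,d}(\PP^n)$, $d\ge0$, if and only if it holds for all smooth projective varieties defined over $\Qbar$.
\end{enumerate}
\end{corollary}

The limit over $d$ behaves quite differently.
Addition of a fixed $p$-plane makes the $C_{p,d}(\PP^n)$ a direct system, and passing to cones defines the suspension
\[
\Sigma\colon C_{p,d}(\PP^n)\longrightarrow C_{p+1,d}(\PP^{n+1}).
\]
Lawson proved that $\Sigma$ is a homotopy equivalence in the limit \cite[Thm.~3]{Lawson}.
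The analogue for rational Chow groups is \cite[Thm.~3.1]{ChenHuChow}, and the integral analogue is left open in \cite[Sec.~5.4]{ChenHuSym}.

\begin{theorem}\label{theorem:suspension}
For $0\le p\le n$, suspension induces an isomorphism of ind-objects
\[
\{M(C_{p,d}(\PP^n))\}_d\xrightarrow{\ \cong\ }\{M(C_{p+1,d}(\PP^{n+1}))\}_d.
\]
Consequently,
\[
\varinjlim_d\CH_q(C_{p,d}(\PP^n))\cong\CH_q(\SP^q(\PP^{n-p})),
\]
and the stable cycle class map in dimension $q$ is split injective, with finite cokernel killed by $q!$.
\end{theorem}

Theorem~\ref{theorem:main} is a global counterpart of Vakil's Murphy's law \cite{Vakil}, which concerns singularity types and, for curves, uses projective spaces of unbounded dimension.
To recover a whole motive, local or birational information is not enough.
We construct an open subset of the Chow variety having an affine space bundle over $Y$ as a family of cycles, together with a map back to $Y$.
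The family contains singular cycles, and the main work is to determine all cycles near them.

Our cycles are projections of divisors $Z$ of high degree on complete intersections $X$ in a rigid variety $T$.
The image of $X$ is a hypersurface with a double locus.
The key observation is that $Z$ crosses this locus many times on only one of the two branches, which prevents the branches from being smoothed together.
Hence a deformation of the cycle forces a deformation of $X$.

Several ingredients are borrowed.
Von Staudt configurations are used to rigidify arithmetic varieties by Paranjape \cite{Paranjape}.
Transferring moduli to complete intersections goes back to Fantechi--Pardini \cite{FantechiPardini} and Vakil.
We also use Jouanolou's device \cite{Jouanolou}, Tougeron's argument on finite determinacy \cite{Tougeron}, Halphen's principle that curves of large genus lie on surfaces of small degree, and depth arguments of Grothendieck and Koll\'ar \cite{SGA2,KollarFlat}.
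The geometric constructions in the proof of Theorem~\ref{theorem:suspension} are those of Lawson and Friedlander \cite{Lawson,Friedlander}.
We add a cancellation argument in a convolution ring.

\section{Direct summands from open subsets}\label{sec:criterion}

This section fixes conventions and reduces Theorem~\ref{theorem:main} to a lifting property for arcs.
Varieties are reduced, separated and of finite type over $\CC$, and may be reducible.
A superscript $\nu$ denotes normalization.
For families of cycles we refer to \cite[Sec.~I.3]{KollarBook}.

\subsection{Motives and arcs}

We use the following facts from \cite[Sec.~4]{Voevodsky}.
The motive with compact support $M^c(W)$ satisfies localization, and equals $M(W)$ for proper $W$.
For smooth $W$ of dimension $w$, it is $M(W)^\vee(w)[2w]$.
For smooth projective $Y$ and arbitrary $W$,
\begin{equation}\label{eq:hom}
\Hom\bigl(M(Y)(r)[2r],M^c(W)\bigr)=\CH_{r+\dim Y}(Y\times W),
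\end{equation}
compatibly with restriction to open subsets of $W$.
A finite bijective morphism of varieties is an isomorphism over a dense open subset.
By noetherian induction, it induces isomorphisms on $M$, $M^c$, Chow groups, Lawson homology and Borel--Moore homology.

An \emph{arc} in $C$ is a morphism $\Spec R\to C$, where $R$ is the local ring of a smooth curve at a closed point.
We say that $\kappa\colon U\to C$ \emph{lifts arcs at} $u\in U$ if every arc centered at $\kappa(u)$ lifts, after a finite base change and completion, to a morphism $\Spec\CC[[t]]\to U$ centered at $u$.

\subsection{The criterion}

\begin{proposition}\label{proposition:criterion}
Let $C$ be projective, let $U$ be smooth and irreducible, and let $\kappa\colon U\to C$ be an injective morphism.
Let
\[
A\xrightarrow{\ \sigma\ }U\xrightarrow{\ \rho\ }Y
\]
be morphisms whose composite is a Zariski locally trivial affine space bundle over a smooth connected projective variety.
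If $\kappa$ lifts arcs at every point of $\sigma(A)$, then the conclusions of Theorem~\ref{theorem:main} hold for $C$, with $r=\dim U-\dim Y$.
\end{proposition}

\begin{proof}
By Zariski's main theorem, $U$ is dense and open in a variety $U'$ finite over $C$.
Let $u\in\sigma(A)$.
Curve selection and arc lifting show that $\kappa(u)$ is not in the closure of $C\setminus\kappa(U)$.
If $u'\in U'$ lies over $\kappa(u)$, choose an arc centered at $u'$ with generic point in $U$, and lift its image to an arc centered at $u$.
The two arcs agree generically because $\kappa$ is injective, so $u'=u$.
Thus $\kappa\sigma(A)$ has an open neighborhood $C^\circ$ over which $\kappa$ is finite and bijective.
Replace $U$ by $\kappa^{-1}(C^\circ)$.

Since $M(\rho\sigma)$ is invertible, $M(Y)$ is a summand of $M(U)$.
By duality, $M(Y)(r)[2r]$ is a summand of $M^c(U)\cong M^c(C^\circ)$.
Cycles on $Y\times C^\circ$ extend to $Y\times C$, so by \eqref{eq:hom} the inclusion of this summand lifts to $M(C)$.
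The lift is again split injective.

For the other theories, choose a smooth projective compactification of $U$ to which $\kappa$ and $\rho$ extend as morphisms $\bar\kappa$ and $\bar\rho$.
Then $\bar\kappa^{-1}(C^\circ)=U$, since $U$ is proper over $C^\circ$.
The injection is $\bar\kappa_*\bar\rho^*$.
A left inverse is restriction to $C^\circ$, followed by $(\kappa_*)^{-1}$, by $\sigma^*$, and by the inverse of $(\rho\sigma)^*$.
For pullbacks and homotopy invariance in Lawson homology, see \cite{FriedlanderGabber}.
All these operations commute with cycle class maps and respect mixed Hodge structures, with the usual twists.
\end{proof}

\section{A family of cycles on a rigid variety}\label{sec:family}

In this section we construct the cycles which will form $\sigma(A)$.
Fix $p\ge1$, and fix $Y$ as in Theorem~\ref{theorem:main}.

\subsection{The rigid variety}

\begin{proposition}\label{proposition:rigid}
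There are a smooth projective rational variety $T$ of dimension at least $p+2$ and an ample line bundle $L$ on $T$ with the following properties.
\begin{enumerate}
\item The tangent bundle satisfies $H^1(T,\Theta_T)=0$, and no nontrivial automorphism of $T$ preserves the class of $L$.
\item There are a smooth irreducible open subscheme $G$ of the Hilbert scheme of $T$, parametrizing subvarieties isomorphic to $\PP^p$, an affine variety $A$, and morphisms $A\to G\to Y$ whose composite is a Zariski locally trivial affine space bundle.
We write $D_a\subset T$ for the subvariety attached to $a\in A$.
\item Every sufficiently high power of $L$ has sections $x_0,\dots,x_{p+1}$ whose common zero locus $\Lambda$ has codimension at least $p+2$ and misses every $D_a$, and such that $x_{p+1}$ vanishes on every $D_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Work at first over $\Qbar$.
Embed $Y$ in $\PP^v$, with $v\ge1$, and embed $Y^+=Y\times\PP^{v+1}$ in $\PP^{N_0}$ by $\OO(2,2)$.
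Then $Y^+$ contains no line.
Regard $\PP^{N_0}$ as a linear subspace of $\PP^N$, where $N=N_0+2p+1$, and let $\mathcal N$ be the normal bundle of $Y^+$ in $\PP^N$.
Choose a finite set $\Gamma_0\subset Y^+(\Qbar)$ on which no nonzero section of $\mathcal N$ vanishes.
In suitable affine coordinates, $\Gamma_0\subset B^N$ for a finite set $B\subset\Qbar$ containing $0$ and $1$.

We enlarge $\Gamma_0$ to a finite configuration of points and lines whose first order deformations preserving incidence are all projectively trivial.
Start with the origin, the coordinate axes, and their unit points and points at infinity.
A projective transformation makes these constant.
For each axis and each $\alpha\in B$, include the point $\alpha$ of that axis and the von Staudt construction, in a coordinate plane, of $P(\alpha)$, where $P$ is the minimal polynomial of $\alpha$.
It uses only joins of distinct points and intersections of distinct lines, and its output is the origin.
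Since $P'(\alpha)\ne0$, the point $\alpha$ is constant.
Next include $B^N$ and the lines through its points parallel to the axes.
These are constant by induction on the number of nonzero coordinates.
Finally include all intersection points of the lines, and call the resulting set of points $\Gamma$.

Obtain $T$ from $\PP^N$ by blowing up first $\Gamma$, then the strict transform of $Y^+$, and then the strict transforms of the lines, which are smooth and disjoint.

For the blowup of a smooth variety $P$ along a smooth center $W$, the derived direct image of the tangent bundle is $\ker(\Theta_P\to N_{W/P})$.
Hence first order deformations of the blowup are blowups of first order deformations of $(P,W)$.
A first order deformation of $T$ therefore comes from deformations of the three centers.
A deformed line meets the exceptional divisors over its marked points along sections, so incidences are preserved.
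We may thus assume that the points and lines are constant.
The sections of the normal bundle of the strict transform of $Y^+$ are the sections of $\mathcal N$ vanishing on $\Gamma\cap Y^+$, so this center is constant too.
Hence $H^1(T,\Theta_T)=0$.

The image of $\operatorname{Aut}(T)$ in $\operatorname{GL}(\Pic T)$ is discrete and preserves the ample cone, an open convex cone containing no line.
It therefore acts properly discontinuously on that cone, and we choose $L$ with trivial stabilizer.
An automorphism preserving $L$ then acts trivially on $\Pic T$.
It descends to a projective transformation fixing $\Gamma$ pointwise, and is the identity.
This proves (1).

Let $Y^\circ\subset Y^+$ be the complement of the finitely many points which lie in $\Gamma$ or on the lines.
The exceptional divisor over $Y^\circ$ is the projectivization of $\mathcal N$.
Let $G\to Y^\circ$ be the bundle of $p$-planes $D$ in its fibers.
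The bundle $N_{D/T}$ is a successive extension of copies of $\OO(1)$ and $\OO$, and one copy of $\OO(-1)$.
Thus $H^1(N_{D/T})=0$ and $H^0(N_{D/T})$ is the tangent space of $G$, so $G$ is open in the Hilbert scheme.
Choose a hyperplane $\PP^v\subset\PP^{v+1}$ such that $\bar A=Y\times\PP^v$ lies in $Y^\circ$, and set
\[
A=\{(y,y')\in\bar A:\eta\ne0\},\qquad \eta=\textstyle\sum_i y_iy_i'.
\]
This is affine and is an $\mathbb A^v$-bundle over $Y$.
A summand $\OO(2,2)^{p+1}$ of $\mathcal N$ embeds $\bar A\times\PP^p$ in $T$.
Taking $D_a=\{a\}\times\PP^p$ proves (2).

Every ample line bundle on $T$ restricts on $\bar A\times\PP^p$ to $\OO(\alpha,\alpha)\boxtimes\OO(\beta)$ with $\alpha,\beta>0$.
Let $u_0,\dots,u_p$ be coordinates on $\PP^p$.
For a high power of $L$, let $x_0,\dots,x_{p+1}$ be general extensions to $T$ of $\eta^\alpha u_0^\beta,\dots,\eta^\alpha u_p^\beta,0$.
Since $\bar A\times\PP^p$ has codimension at least $p+2$, so does $\Lambda$.
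This proves (3).
\end{proof}

\subsection{Complete intersections}

Set
\[
N=\dim T,\qquad c=N-p-1,\qquad b=\dim A.
\]
Replace $L$ by a very ample power to which Proposition~\ref{proposition:rigid}(3) applies, which separates first order jets at any $3b+3$ points, and whose positive powers have no higher cohomology.
Kodaira vanishing and rationality give $H^i(T,L^j)=0$ for $0<i<N$ and all $j$.

Call a coherent sheaf \emph{$\lambda$-spanned} if its global sections surject onto every quotient of length at most $\lambda$.
If $\mathcal G$ is globally generated, every quotient of $\mathcal G\otimes L^\lambda$ is $\lambda$-spanned.

\begin{lemma}\label{lemma:ci}
Given $\lambda$, the following holds for all large $m$, all $D\in G$, and all normal complete intersections $X\supset D$ of $c$ members of $|L^m|$.
\begin{enumerate}
\item We have $H^1(X,\Theta_T|_X)=0$ and $H^1(X,L^j)=0$ for all $j$.
The restriction $\bigoplus_jH^0(T,L^j)\to\bigoplus_jH^0(X,L^j)$ is surjective, with kernel generated by the $c$ equations.
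\item The sheaf $\OO_X(D)$ is Cohen--Macaulay, with $h^0=1$ and $h^1=0$.
\item The sheaves $\omega_X\otimes L^j$ and $\omega_X(-D)\otimes L^j$ are $\lambda$-spanned for $j\ge-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Koszul resolution, Serre vanishing and duality, since $c\le N-2$.
Part (3) follows from $\omega_X=(\omega_T\otimes L^{cm})|_X$ and Serre's theorem for the universal ideal over $G$.
As $X$ is Gorenstein and $D$ is Cohen--Macaulay, $\OO_X(-D)$ and its dual are Cohen--Macaulay, and there is an exact sequence
\[
0\longrightarrow\OO_X\longrightarrow\OO_X(D)\longrightarrow\omega_D\otimes\omega_X^{-1}\longrightarrow0.
\]
The last term is a negative line bundle on $\PP^p$.
This proves (2) for $p\ge2$.
For $p=1$, the connecting map into $H^2(\OO_X)$ is injective, because it is dual to the surjection $H^0(\omega_X)\to H^0(\omega_X|_D)$.
\end{proof}

\subsection{Two genericity lemmas}

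We need to control every member of a family over $A$, so Bertini's theorem must be replaced by the following statements.
Call two tuples of points \emph{disjoint} if they have no entry in common.

\begin{lemma}\label{lemma:multipoint}
Let $V$ be a finite-dimensional affine space, and let $\Xi\subset A\times T^i$ and $\mathcal B\subset\Xi\times V$ be constructible.
Suppose that each $\Xi_a$ has dimension at most $\epsilon$, and that its projections to $T$ have finite fibers.
Suppose that, for any $b+1$ pairwise disjoint elements of $\Xi_a$, the condition on $v$ that all of them lie in $\mathcal B_{a,v}$ has codimension at least $(b+1)\gamma$.
Then a general $v$ has the following property for all $a$.
If $\gamma\le\epsilon$, then $\dim\mathcal B_{a,v}\le\epsilon-\gamma$.
If $\gamma>\epsilon$, then $\mathcal B_{a,v}$ has no $b+1$ pairwise disjoint elements.
\end{lemma}

\begin{proof}
For general $v$, the set of $(a,\xi_0,\dots,\xi_b)$ with pairwise disjoint $\xi_j\in\mathcal B_{a,v}$ has dimension at most $b+(b+1)(\epsilon-\gamma)$.
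This is negative if $\gamma>\epsilon$.
Otherwise, a fiber $\mathcal B_{a,v}$ of dimension greater than $\epsilon-\gamma$ would contribute at least $(b+1)(\epsilon-\gamma+1)$, which is too large.
\end{proof}

Let $\OO=\CC[[z_1,\dots,z_N]]$, with maximal ideal $\fm$.
For $g\in\OO^j$, let $\tau(g)$ be the colength of the ideal $J(g)$ generated by the entries of $g$ and the $j\times j$ minors of $dg$.

\begin{lemma}\label{lemma:tougeron}
Let $I$ be $\OO$ or the ideal of a coordinate axis, and let $1\le j<N$.
The condition $\tau(g)\ge k$ on $g\in I^j$ defines a closed subset of $(I/\fm^{k+1}I)^j$ whose codimension tends to infinity with $k$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, the condition says that $J(g)+\fm^k$ has colength at least $k$.
It is therefore a closed condition on the indicated jet.
Each closed set lies in the preimage of the preceding one.
If the codimensions were bounded, they would be eventually constant, and the components of that codimension would form a decreasing sequence of nonempty finite sets.
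Some jet would then have $\tau=\infty$ for all its extensions.

Take a polynomial representative of that jet and add general polynomials in $\fm^{k+1}I$ of large degree.
By Bertini's theorem, the zero scheme is smooth away from the origin and from $V(I)$.
If $I\ne\OO$, it is also smooth at a general point of the axis.
Thus $\tau<\infty$, a contradiction.
\end{proof}

\subsection{The family}

If $p=1$, choose $k$ so that the codimensions in Lemma~\ref{lemma:tougeron} exceed $b+N$, and put $\lambda=3bk$.
If $p\ge2$, put $k=\lambda=1$.
By the \emph{jet} at $x$ of a section vanishing on $D_a$ we mean its class modulo $\fm_x^{k+1}I_{D_a}$.

Let $\cD_A\subset A\times T$ be the family of the $D_a$.
Let $\Lambda'\subset T$ be closed and disjoint from every $D_a$, and let $w\in H^0(T,L)$.
Since $A$ is affine, some twist of the ideal of $\cD_A\cup(A\times\Lambda')$ is generated by finitely many sections.
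Multiply these by all sections of a power of $L$ on $T$, and translate by one section which is zero on $\cD_A$ and $w^j$ on $A\times\Lambda'$.
For $j\gg0$ this gives a finite-dimensional affine space $V_j(\Lambda',w)$ of sections of $L^j$ with the same restrictions.
For every $a$, its members have arbitrary jets at any $2b+2$ points outside $\Lambda'$.
Their restrictions to a positive-dimensional irreducible subvariety not contained in $D_a\cup\Lambda'$ form a space of dimension at least $j$ minus a constant.

Fix $m$ so large that Lemma~\ref{lemma:ci} holds, the spaces $V_m(\Lambda,w)$ exist, and the homogeneous ideal of $T$ under $|L|$ is generated in degrees less than $m$.
Put $s=m^c(L^N)$.

\begin{proposition}\label{proposition:X}
There are sections $g_1,\dots,g_c$ of $L^m$ on $A\times T$ and $x_{p+2}\in H^0(T,L)$ such that the following holds for every $a\in A$.
\begin{enumerate}
\item The $g_i$ define a normal complete intersection $X_a\supset D_a$ disjoint from $\Lambda$.
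If $p\ge2$, its singular locus has codimension at least three.
If $p=1$, its Jacobian ideal has colength at most $\lambda$.
\item The finite map $f=(x_0:\dots:x_{p+2})$ sends $X_a$ birationally onto a hypersurface $S_a\subset\PP^{p+2}$ of degree $s$.
Outside a subset of codimension two, the singular points of $S_a$ are double normal crossing points.
Moreover, $f(D_a)\not\subset\Sing S_a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\dim\Lambda<c$, there are $w_1,\dots,w_c\in H^0(T,L)$ without common zero on $\Lambda$.
Take general $g_i\in V_m(\Lambda,w_i)$.
A singular point outside $D_a$ imposes $N+1$ conditions.
At a point of $D_a$, the differential is a $c\times(c+1)$ matrix, which drops rank in codimension two.
By Lemma~\ref{lemma:multipoint}, $\Sing X_a$ has dimension at most $p-2$ if $p\ge2$, and has at most $2b$ points if $p=1$.
In particular, $X_a$ is a normal complete intersection.

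For $p=1$, Lemma~\ref{lemma:tougeron} and a dimension count give $\tau(g)<k$ at every $(a,x)$, proving (1).
The same count, applied to $c+1$ functions, gives a property of general $g$ to be used below:
\begin{equation}\label{eq:jets}
\operatorname{codim}\{(a,x,\theta):\tau_x(g_a,\theta)\ge k\}>b+N.
\end{equation}
Here the codimension is taken in the bundle of jets $\theta$, separately over $\cD_A$ and over its complement.
The condition is invariant under multiplication of $\theta$ by a unit, so \eqref{eq:jets} applies to jets of sections of any power of $L$.

The map $\pi=(x_0:\dots:x_{p+1})\colon X_a\to\PP^{p+1}$ is finite.
Let $B_a$ be the union of its branch locus and $\pi(D_a)$.
Apply Lemma~\ref{lemma:multipoint} to $x_{p+2}\in H^0(T,L)$ in the following four cases.
\[
\begin{array}{llc}
\Xi_a&\mathcal B&(\epsilon,\gamma)\\ \hline
\text{pairs in a fiber of $\pi$ over $B_a$}&\text{equal images under $f$}&(p,1)\\
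\text{smooth points where $d\pi$ has corank one}&\text{$df$ is not injective}&(p,1)\\
\text{triples in a fiber of $\pi$}&\text{equal images under $f$}&(p+1,2)\\
\text{pairs in a fiber of $\pi$ not over $B_a$}&\text{the two branches are tangent}&(p+1,2)
\end{array}
\]
For general $x_{p+2}$ and all $a$, each bad set has dimension at most $p-1$.
So does $\Sing X_a$.
So does the locus where $d\pi$ has corank at least two, because $\pi$ is generically immersive on every subvariety.
Outside the images of these sets, a point of $S_a$ is smooth or is a transverse crossing of two branches, and the latter does not occur over $B_a$.
This proves (2).
\end{proof}

The function $\chi(j)=h^0(X_a,L^j)$ is independent of $a$ and is asymptotic to $sj^{p+1}/(p+1)!$.
We may therefore fix $j_1\ge j_0>s$ with
\begin{equation}\label{eq:halphen}
\chi(j_0)<\binom{j_0+p+2}{p+2},\qquad
\chi(j_1)<\binom{j_1+p+2}{p+2}-\binom{j_1-s+p+1}{p+2}.
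\end{equation}
To reach all large degrees, we shall add to our cycles one of the smooth $p$-dimensional varieties
\[
Q_l=\Bigl\{x_{p-1}=0,\quad x_{p+1}x_{p+2}^{l-1}=\sum_{i\le p+1}x_i^l\Bigr\}\subset\PP^{p+2},
\qquad 2\le l\le s+1.
\]

\begin{proposition}\label{proposition:Z}
For every sufficiently large $e$, there is a section $h$ of $L^e$ on $A\times T$ whose divisor on each $X_a$ is $D_a+Z_a$, where $Z_a$ has the following properties.
\begin{enumerate}
\item The divisor $Z_a$ is prime, its degree $d_e=es-\deg_LD_a$ exceeds $j_1^2$, and $f(Z_a)\not\subset\Sing S_a$.
If $p=1$, its $\delta$-invariant is at most $\lambda$.
\item The map $H^0(X_a,L^j)\to H^0(Z_a^\nu,L^j)$ is bijective for $0\le j\le j_1$.
\item Every $p$-dimensional component $\Delta$ of $\Sing S_a$ contains a closed subset $\Omega$ of pure dimension $p-1$ and degree greater than $s^3$, whose general points are double normal crossing points with exactly one preimage on $Z_a$.
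\item The intersection $f(Z_a)\cap Q_l$ has dimension at most $p-2$ for all $l$. It is empty if $p=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda'\subset T$ be the union over $l$ of the loci
\[
x_0=\dots=x_{p-1}=0,\qquad x_{p+1}x_{p+2}^{l-1}=x_p^l+x_{p+1}^l.
\]
The section $x_{p+1}$ has no zero on $\Lambda'\setminus\Lambda$.
Hence $\Lambda'$ misses $D_a$ and meets $X_a$ in a finite set.
Take a general $h\in V_e(\Lambda',x_{p+1})$.
It has no zero on $X_a\cap\Lambda'$.
Thus $f(Z_a)\cap Q_l$ misses the linear space $x_0=\dots=x_{p-2}=0$ of codimension $p-1$, which proves (4).

On the smooth locus of $X_a$, regard $h$ as a section of $L^e(-D_a)$.
Lemma~\ref{lemma:multipoint}, with $(\epsilon,\gamma)=(p,1)$ and $(p+1,p+2)$, shows that $D_a\not\subset Z_a$ and that $Z_a$ has at most $b$ singular points outside $\Sing X_a$.
The ideal of $Z_a$ is $\OO_{X_a}(D_a)\otimes L^{-e}$, so $Z_a$ is Cohen--Macaulay and reduced.
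It is normal if $p\ge2$.

If $p=1$, then \eqref{eq:jets} gives $\tau(g,h)<k$ everywhere.
At a point of a reduced complete intersection curve $W$, the $\delta$-invariant is the length of $\omega_W/\omega_{W^\nu}$.
This is at most the length $\tau$ of the cokernel of $\Omega_W\to\omega_W$.
Apply this to $W=D_a\cup Z_a$.
As $Z_a$ has at most $3b$ singular points, we obtain $\delta(Z_a)\le\lambda$.

By duality and Serre vanishing over $A$, the sheaf $\OO_{X_a}(D_a)\otimes L^{j-e}$ has no $H^0$ or $H^1$ for $j\le j_1$ and $e\gg0$.
Thus $H^0(X_a,L^j)=H^0(Z_a,L^j)$, proving (2) for $p\ge2$.
For $p=1$, the sheaf $\omega_{Z_a}\otimes L^{-j}$ is a quotient of $\omega_{X_a}(-D_a)\otimes L^{e-j}$, so it is $\lambda$-spanned.
It therefore has the same $H^1$ as its subsheaf $\omega_{Z_a^\nu}\otimes L^{-j}$, and duality gives (2).
The case $j=0$ shows that $Z_a$ is irreducible.
A partial derivative of the equation of $S_a$ cuts on $X_a$ a divisor of degree $s(s-1)<d_e$, so $f(Z_a)\not\subset\Sing S_a$.
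This proves (1).

For (3), let $\Delta^\circ\subset\Delta$ be the set of double normal crossing points outside $f(D_a)$.
As $a$ and $\Delta$ vary, the $(p-1)$-dimensional part of $\Delta\setminus\Delta^\circ$ has degree bounded by a constant $M_0$ independent of $e$.
Apply Lemma~\ref{lemma:multipoint}, with $(\epsilon,\gamma)=(p,2)$, to the points of $\Delta^\circ$ having both preimages on $Z_a$.
They form a set of dimension at most $p-2$ if $p\ge2$, and there are at most $b$ of them if $p=1$.

Let $\widetilde\Delta$ be a component of $f^{-1}(\Delta)$ dominating $\Delta$.
The fibers of $f$ have at most $s$ points.
It therefore suffices that the reduced zero locus of $h$ on $\widetilde\Delta$ be a divisor of degree greater than $M=s(s^3+M_0+b)$.
The $(p-1)$-cycles of degree at most $M$ in $T$ form a bounded family.
A section on $\widetilde\Delta$ with a prescribed zero set has finitely many possibilities up to a scalar.
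Hence the unsuitable restrictions of $h$ form a set of dimension bounded independently of $a$ and $e$.
All restrictions form a space whose dimension tends to infinity with $e$, uniformly in $a$.
For large $e$, the unsuitable $h$ thus have codimension greater than $b$ for each $a$, and a general $h$ works for all $a$.
\end{proof}

\section{Lifting of arcs}\label{sec:lifting}

This section shows that every cycle near $f(Z_a)$ arises from the same construction.
Fix $n\ge p+2$ and $e$ as in Proposition~\ref{proposition:Z}.
We regard $\PP^{p+2}$ as a coordinate subspace of $\PP^n$.

\subsection{The parameter space}

Consider quadruples $(D,X,[h],[\phi])$, where $D\in G$, the scheme $X\supset D$ is a normal complete intersection of $c$ members of $|L^m|$, and
\[
[h]\in\PP H^0(X,L^e(-D)),\qquad [\phi]\in\PP\bigl(H^0(T,L)^{n+1}\bigr).
\]
They form a smooth irreducible variety, built from $G$ by taking Grassmann bundles and open subsets.
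Let $U$ be the open subset where $Z=\dv(h)-D$ is prime, $\phi$ defines a morphism $X\to\PP^n$, and this morphism is a closed immersion over a neighborhood of some point of $\phi(Z)$.
We obtain morphisms
\[
A\xrightarrow{\ \sigma\ }U\xrightarrow{\ \rho\ }Y,\qquad
\kappa\colon U\longrightarrow C_{p,d_e}(\PP^n),
\]
where $\sigma(a)=(D_a,X_a,[h_a],[f])$, the map $\rho$ factors through $G$, and $\kappa$ sends a quadruple to $\phi(Z)$.

\begin{lemma}\label{lemma:injective}
The morphism $\kappa$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\phi(Z)=\phi'(Z')$.
Since $d_e>s^2$, B\'ezout's theorem \cite[Ex.~8.4.2]{Fulton} gives $\phi(X)=\phi'(X')$.
Both $X$ and $X'$ are normalizations of this variety.
Hence there is an isomorphism $X\cong X'$ which respects $L$, the maps to $\PP^n$, and the divisors $Z$ and $Z'$.
As $H^0(X,L)=H^0(T,L)$, it is induced by a projective transformation.
This transformation preserves $T$, which is the intersection of the hypersurfaces of degree less than $m$ containing $X$.
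It is the identity by Proposition~\ref{proposition:rigid}(1).
Finally, $D$ and $D'$ are linearly equivalent on $X$, so they coincide by Lemma~\ref{lemma:ci}(2).
\end{proof}

\subsection{Extension of sections}

Let $R$ be the local ring of a smooth curve or its completion, with uniformizer $t$ and fraction field $K$.
Let $\cX$ be normal, integral, flat and projective over $R$, of relative dimension $p+1$.
Suppose that its special fiber $X_0$ is integral and smooth in codimension one, and let $X$ be the normalization of $X_0$.

For a reflexive sheaf $\cF$ of rank one on $\cX$, put $\cF^\dagger=\mathcal Hom(\cF,\omega_{\cX/R})$.
Both sheaves are invertible along the smooth locus of $X_0$.
Their restrictions to $X_0$ are torsion free, so they embed in reflexive sheaves $F$ and $F^\dagger=\mathcal Hom(F,\omega_X)$ on $X$ which agree with them on that locus.
Set
\[
\cE=\operatorname{coker}(\cF^\dagger/t\cF^\dagger\longrightarrow F^\dagger).
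\]

\begin{lemma}\label{lemma:extension}
Assume that $F$ is Cohen--Macaulay and $H^1(X,F)=0$.
If $p\ge2$, assume that $\cE$ is supported in codimension at least three in $X_0$.
If $p=1$, assume that $H^0(F^\dagger)\to H^0(\cE)$ is surjective.
Then $H^0(\cX,\cF)\to H^0(X,F)$ is surjective.
\end{lemma}

\begin{proof}
Suppose that $p\ge2$ and that $x$ is a generic point of the support of $\cE$.
The sheaf $F^\dagger$ has depth at least three at $x$.
Hence $H^1_x(\cF^\dagger/t)=\cE_x$ and $H^2_x(\cF^\dagger/t)=0$, which gives
\[
0\longrightarrow\cE_x\longrightarrow H^2_x(\cF^\dagger)\xrightarrow{\ t\ }H^2_x(\cF^\dagger)\longrightarrow0.
\]
Since $\cF^\dagger$ satisfies $S_2$, the module $H^2_x(\cF^\dagger)$ has finite length by Grothendieck's finiteness theorem \cite[Exp.~VIII]{SGA2}.
Thus $\cE_x=0$, and so $\cE=0$.

By duality, $H^p(F^\dagger)=0$.
In both cases it follows that
\[
H^p(\cF^\dagger/t)=0,\qquad H^{p+1}(\cF^\dagger/t)=H^{p+1}(F^\dagger)=H^0(F)^\vee.
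\]
Therefore $H^{p+1}(\cF^\dagger)$ is free of rank $h^0(F)$.
Duality on the generic fiber shows that $H^0(\cF)$ has the same rank.
The injection $H^0(\cF)/t\to H^0(F)$ is thus bijective.
\end{proof}

\subsection{Recovering the complete intersection}

Fix $a\in A$ and omit it from the notation.
Take an arc $\Spec R\to C_{p,d_e}(\PP^n)$ centered at $f(Z)$.
The closure of its generic cycle is an integral scheme $\cZ'\subset\PP^n_R$.
Linear projection maps it finitely onto a scheme $\cZ''\subset\PP^{p+2}_R$.
This map is birational, since the special cycle of the pushforward has multiplicity one.

Let $\cZ^\nu$ be the common normalization.
Its special fiber is irreducible, generically reduced and without embedded points, so it is integral with normalization $Z^\nu$.
By Proposition~\ref{proposition:Z}(2),
\begin{equation}\label{eq:sections}
H^0(\cZ^\nu,\OO(j))/t\ \subset\ H^0(Z^\nu,L^j)=H^0(X,L^j)\qquad(0\le j\le j_1).
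\end{equation}

\begin{lemma}
The scheme $\cZ''$ lies on a flat family of hypersurfaces $\cS\subset\PP_R^{p+2}$ with special fiber $S$.
\end{lemma}

\begin{proof}
By \eqref{eq:sections} and the first inequality of \eqref{eq:halphen}, $\cZ''_K$ lies on an integral hypersurface of degree $s'\le j_0$.
Since $d_e>j_0j_1$, every form of degree $j_1$ vanishing on $\cZ''_K$ is a multiple of its equation.
The second inequality now forces $s'\le s$.
The limiting hypersurface contains $f(Z)$, whose degree exceeds $s^2$.
It therefore contains $S$, and equals $S$.
\end{proof}

Let $\cX$ be the normalization of $\cS$, and let $\cL$ be the pullback of $\OO(1)$.
The next lemma is the central step.

\begin{lemma}\label{lemma:double}
The special fiber $X_0$ of $\cX$ is integral and smooth in codimension one, with normalization $X$.
\end{lemma}

\begin{proof}
Let $\Phi$ be an equation of $\cS$, and let $\Omega\subset\Delta$ be as in Proposition~\ref{proposition:Z}(3).
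Choose general affine coordinates $v_1,v_2,z_1,\dots,z_p$.
At a general point of each component of $\Omega$, the Hessian of $\Phi$ in $v_1,v_2$ is nondegenerate.
Consider
\[
J=\{\Phi=\partial\Phi/\partial v_1=\partial\Phi/\partial v_2=0\}.
\]
By B\'ezout's theorem, the $(p-1)$-dimensional components of $J_K$ have total degree at most $s^3$.
Their specialization cannot contain $\Omega$.
Let $q$ be a general point of a component of $\Omega$ which it does not contain.

By the Morse lemma with parameters, a formal change of $v_1,v_2$ at $q$ gives
\[
\Phi=v_1v_2-\varepsilon(z,t),\qquad J=\{v_1=v_2=\varepsilon=0\}.
\]
Here $t$ divides $\varepsilon$, because $S$ is singular along $\Delta$.
Suppose that $\varepsilon\ne0$.
A prime factor of $\varepsilon$ other than $t$ would give a $(p-1)$-dimensional component of $J_K$ whose closure contains $q$.
Thus $\varepsilon$ is a unit times $t^i$, with $i\ge1$, and
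\[
\widehat\OO_{\cS,q}\cong\CC[[v_1,v_2,z,t]]/(v_1v_2-t^i).
\]
This cyclic quotient singularity has finite class group.
The divisor $\cZ''$ is therefore, formally and as a set, the zero locus of one function vanishing at $q$.
That function cuts a divisor on each of the two branches of $S$.
Hence $f^{-1}(f(Z))$ has dimension $p$ at both preimages of $q$.
Its only $p$-dimensional component is $Z$, since $f(Z)\not\subset\Sing S$.
So both preimages lie on $Z$, contrary to the choice of $\Omega$.

It follows that $\varepsilon=0$, and $\cX$ is smooth over $R$ above a neighborhood of $q$.
This applies to every $\Delta$, so $X_0$ is smooth in codimension one.
It is finite and birational over $S$, and it has no embedded points because $\cX$ is normal.
\end{proof}

\begin{lemma}\label{lemma:normal}
We have $X_0=X$.
\end{lemma}

\begin{proof}
Take a resolution $\mu\colon\cX'\to\cX$ in which the strict transform $\widetilde X$ of $X_0$ is smooth.
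Consider the residue sequence
\[
0\longrightarrow\omega_{\cX'}\longrightarrow\omega_{\cX'}(\widetilde X)\longrightarrow\omega_{\widetilde X}\longrightarrow0.
\]
Grauert--Riemenschneider vanishing gives $R^1\mu_*\omega_{\cX'}=0$.
Thus every local section of $\mu_*\omega_{\widetilde X}$ is the residue of a form $\alpha$ with $t\alpha\in\omega_\cX$.
Consequently, the image of $\omega_{\cX/R}$ in $\omega_X$ contains $\mu_*\omega_{\widetilde X}$.
The latter contains the image of $\Omega_X^{p+1}$, which is $\omega_X$ multiplied by the Jacobian ideal.

By Proposition~\ref{proposition:X}(1) and Lemma~\ref{lemma:ci}, the hypotheses of Lemma~\ref{lemma:extension} now hold for $\cF=\cL$.
So every section of $L$ on $X$ comes from $X_0$.
The embedding of $X$ by $|L|$ therefore factors through $X_0$, and the normalization map is a closed immersion.
\end{proof}

\subsection{Recovering the remaining data}

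\begin{proposition}\label{proposition:lifting}
The morphism $\kappa$ lifts arcs at every point of $\sigma(A)$.
\end{proposition}

\begin{proof}
Keep the preceding notation, and replace $R$ by its completion.
Since $H^1(X,\Theta_T|_X)=0$, the inclusion $X\subset T$ extends to all infinitesimal neighborhoods of $X$ in $\cX$.
Grothendieck's existence theorem gives a closed immersion $\cX\subset T_R$.
As $H^1(X,\OO_X)=0$, we have $\cL\cong L|_\cX$.
By Lemma~\ref{lemma:ci}(1), the $c$ equations of $X$ lift to equations vanishing on $\cX$, and by flatness they define $\cX$.

Let $\cZ\subset\cX$ be the strict transform of $\cZ''$.
It is a Weil divisor with special cycle $Z$.
We apply Lemma~\ref{lemma:extension} to $\cF=\cL^e(-\cZ)$, for which
\[
F\cong\OO_X(D),\qquad F^\dagger\cong\omega_X(-D).
\]
The sheaf $\cE$ is supported on $\Sing X$, which suffices for $p\ge2$.

Let $p=1$.
Flatness and duality on the normal surface $\cX_K$ give $\chi(\cF^\dagger/t)=\chi(\cF/t)$, and likewise $\chi(F^\dagger)=\chi(F)$.
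The length of $\cE$ is therefore the colength of $\cF/t$ in $F$, namely $\chi(\OO_{\cZ_0})-\chi(\OO_Z)$.
On the other hand,
\[
\chi(\OO_{\cZ_0})=\chi(\OO_{\cZ_K})\le\chi(\OO_{\cZ^\nu_K})=\chi(\OO_{(\cZ^\nu)_0})\le\chi(\OO_{Z^\nu}).
\]
Thus $\cE$ has length at most $\delta(Z)\le\lambda$, and Lemma~\ref{lemma:ci}(3) gives the required surjectivity.

In both cases $h$ lifts to a section $\widetilde h$ of $\cF$.
Write $\dv(\widetilde h)=\cZ+\cD$.
The special cycle of $\cD$ is $D$, so $\cD$ is integral and its special fiber is generically reduced with smooth support.
Hironaka's lemma \cite[Lem.~III.9.12]{Hartshorne} shows that this fiber is $D$.
Hence $\cD$ is an $R$-point of $G$.

Finally, \eqref{eq:sections} and Nakayama's lemma show that $H^0(T,L)\otimes R\to H^0(\cZ^\nu,\cL)$ is bijective.
The $n+1$ coordinates of $\cZ^\nu\to\PP^n_R$ therefore define a tuple $\phi$ which specializes to $f$.
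The quadruple $(\cD,\cX,[\widetilde h],[\phi])$ is an $R$-point of $U$ centered at $\sigma(a)$, and its image under $\kappa$ is the given arc.
\end{proof}

\section{Universality and its consequences}

We now combine the preceding sections.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Every sufficiently large $d$ can be written as $d_e+l$, with $e$ as in Proposition~\ref{proposition:Z} and $2\le l\le s+1$.
The smooth hypersurfaces of degree $l$ in $(p+1)$-planes of $\PP^n$ form a smooth irreducible open subscheme $U_l$ of the Hilbert scheme.
Since $l<d_e$, Lemma~\ref{lemma:injective} shows that
\[
U\times U_l\longrightarrow C_{p,d}(\PP^n),\qquad(u,Q)\longmapsto\kappa(u)+Q,
\]
is injective.

Consider an arc centered at $f(Z_a)+Q_l$.
After a finite base change, the components of its generic cycle are geometrically irreducible.
The specialization of each is connected in codimension one, by Zariski's connectedness theorem applied to general curve sections.
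By Proposition~\ref{proposition:Z}(4), the arc is therefore a sum of arcs centered at $f(Z_a)$ and at $Q_l$.
The first lifts to $U$ by Proposition~\ref{proposition:lifting}, and the second lifts to $U_l$ by Hironaka's lemma.
Proposition~\ref{proposition:criterion}, applied to $a\mapsto(\sigma(a),Q_l)$, proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:main}]
The Griffiths group is the kernel of $L_qH_{2q}\to H_{2q}$, since $L_qH_{2q}$ is the group of $q$-cycles modulo algebraic equivalence \cite{Friedlander}.
For (1), apply Theorem~\ref{theorem:main} to an elliptic modular threefold with Griffiths group of infinite rank \cite{SchoenCM}, and to the cube of the Fermat cubic curve, for which $\CH^2/7$ is infinite \cite{SchoenModn}.
For (2), take a Godeaux--Serre variety whose fundamental group is the given group \cite{Serre}.
These varieties can all be defined over $\Qbar$.

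The homological Hodge conjecture for a projective variety $C$ asserts that every morphism of mixed Hodge structures $\QQ(q)\to H_{2q}(C,\QQ)$ comes from a rational cycle class \cite[Sec.~7]{Jannsen}.
By Theorem~\ref{theorem:main}, its validity for the Chow varieties implies its validity for every $Y$.
Conversely, a Hodge class on $C$ lies in the lowest weight part, which is a quotient of the homology of a resolution.
It lifts to a Hodge class there by semisimplicity, and a Chow variety has a resolution defined over $\Qbar$.
\end{proof}

\section{Suspension and the stable motive}

This section proves Theorem~\ref{theorem:suspension} and is independent of Sections~\ref{sec:family} and~\ref{sec:lifting}.
The operations on cycles used below are morphisms after seminormalization; see \cite[Secs.~2--3]{Friedlander}.
Seminormalization does not change motives, so we treat them as morphisms.

\subsection{A convolution ring}

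Let $\Pi\subset\PP^n$ be the $p$-plane defining the direct system.
For a variety $W$, set
\[
\mathcal R_{p,n}(W)=\varinjlim_d\Hom\bigl(M(W),M(C_{p,d}(\PP^n))\bigr).
\]
The diagonal of $W$ and addition of cycles make this a commutative ring, contravariant in $W$.
A morphism $u\colon W\to C_{p,d}(\PP^n)$ has a class $[u]$, which is invariant under $\mathbb A^1$-homotopy.
We have $[u+v]=[u][v]$, and the constant map $d\Pi$ has class $1$.

\begin{lemma}\label{lemma:unit}
Every class $[u]$ is invertible.
\end{lemma}

\begin{proof}
Let $\Pi'$ be an $(n-p-1)$-plane disjoint from $\Pi$.
On the cycles missing $\Pi'$, the linear contraction of $\PP^n\setminus\Pi'$ onto $\Pi$ gives an $\mathbb A^1$-homotopy to $d\Pi$.
Every cycle misses some such $\Pi'$.
Thus $[u]-1$ vanishes on each member of a finite open cover of $W$.

If $\alpha$ vanishes on an open set $O$ and $\beta$ vanishes on $O'$, then $\alpha\beta$ vanishes on $O\cup O'$.
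Indeed, $\alpha\otimes\beta$ factors through the motive of $W\times W$ relative to $(O\times W)\cup(W\times O')$, and the diagonal maps $O\cup O'$ into this union.
Hence $[u]-1$ is nilpotent.
\end{proof}

\subsection{The suspension theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:suspension}]
Use coordinates $(x:w)$ on $\PP^{n+1}$, with $\PP^n=\{w=0\}$.
Put $W=C_{p,d}(\PP^n)$ and $W'=C_{p+1,d}(\PP^{n+1})$, with identity maps $\iota$ and $\iota'$.
On cycles having no component in $\PP^n$, intersection with $\PP^n$ defines a morphism $\varrho$.
Scaling $w$ gives an $\mathbb A^1$-homotopy between the identity of this locus and $\Sigma\varrho$; see \cite[Sec.~4]{Lawson} and \cite[Sec.~3]{Friedlander}.

For a form $P(x)$ of degree $e$, the hypersurface $(w'-w)^e=P(x)$ in $\PP^{n+2}$ is finite and flat of degree $e$ over $\PP^{n+1}$, both through $(x:w)$ and through $(x:w')$.
Pullback by the first map and pushforward by the second define
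\[
\Psi_P\colon W'\longrightarrow C_{p+1,ed}(\PP^{n+1}).
\]
The family $\Psi_{tP}$ joins $\Psi_P$ to multiplication by $e$, and $\Psi_P(\Sigma Z)=e\Sigma Z$ for all $Z\in W$.

The cycle $\Psi_P(Z')$ has a component in $\PP^n$ only if $(-w)^e=P(x)$ on a component of $Z'$.
Such a component misses the vertex and has positive-dimensional image in $\PP^n$, so this imposes at least $e+1$ conditions on $P$.
For $e\ge\dim W'$ and general $P$, the composite $u_e=\varrho\Psi_P$ is therefore defined on all of $W'$.
Composition and precomposition with $\Sigma$ are ring homomorphisms, and they satisfy
\[
\Sigma_*[u_e]=[\iota']^e,\qquad \Sigma^*[u_e]=[\iota]^e.
\]
By Lemma~\ref{lemma:unit}, we may form $\theta=[u_{e+1}][u_e]^{-1}\in\mathcal R_{p,n}(W')$.
Then $\Sigma_*\theta=[\iota']$ and $\Sigma^*\theta=[\iota]$.
For large $d'$, this gives a morphism $M(W')\to M(C_{p,d'}(\PP^n))$ whose two composites with suspension are the transition maps.
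Hence $\Sigma$ is an isomorphism of ind-objects.

By \eqref{eq:hom}, iterated suspension identifies the stable Chow groups with those of $\SP^\infty(\PP^{n-p})$.
Lawson's theorem does the same for homology.
The remaining assertions are then those of \cite[Thm.~1.3]{ChenHuSym}.
\end{proof}

\subsection{Final remark}

We give no effective bound for $d$ in Theorem~\ref{theorem:main}, and the twist $r$ depends on $d$.
Theorem~\ref{theorem:suspension} concerns the direct limit.
Neither result therefore determines the behavior of $\CH_q(C_{p,d}(\PP^n))$ at finite stages for a fixed $q$.
We also make no assertion about motives of singular varieties $Y$.

\end{document}
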